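\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\F}{\mathcal F}

\title{Density and dimension of sums of products\\ of random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R=Q_1+M_1Q_2+M_1M_2Q_3+\ldots$ be a nonconstant perpetuity built from independent copies of a pair $(M,Q)$. Under mild moment conditions we prove that $R$ has a density unless $(M,Q)$ is concentrated on a set of Hausdorff dimension zero. It is in fact enough that, around a set of points of positive probability, balls of radius $r$ have probability $o(\exp(-A(\ln\ln\frac1r)^2))$ for every $A$. No fixed $A$ is sufficient. We also prove that the law of $R$ has Hausdorff dimension one whenever $(M,Q)$ is not purely atomic, which implies a conjecture of Hochman on uncountable families of similarities. Finally, let $Q=1$ and let $M\in(0,1)$ have a H\"older distribution function and all negative moments. Then $R$ has a smooth density, and the logarithmic tail asymptotics found by Ko{\l}odziejek hold for this density.
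\end{abstract}

\noindent\emph{MSC:} 60H25, 60G30, 28A80.\\
\emph{Keywords:} perpetuity, absolute continuity, Hausdorff dimension, tail asymptotics.

\section{Introduction}
Let $(M_n,Q_n)$, $n\ge1$, be independent copies of a real random pair $(M,Q)$, and put $\Pi_0=1$, $\Pi_n=M_1\cdots M_n$. This paper is about the \emph{perpetuity}
\begin{equation}\label{perp}
R=\sum_{n\ge1}\Pi_{n-1}Q_n ,
\end{equation}
which solves the stochastic equation $R\stackrel d=Q+MR$ with $R$ independent of $(M,Q)$. We call $(M,Q)$ the \emph{generator}. We write $\mu$ for its law and $\nu$ for the law of $R$. The basic hypothesis is
\begin{equation}\label{A}
\begin{gathered}
\E\big|\ln|M|\big|<\infty,\qquad \E\ln|M|<0,\qquad \E\ln^+|Q|<\infty,\\
\P(Q+Mx=x)<1\quad\text{for every }x\in\RR .
\end{gathered}
\end{equation}
The first line makes \eqref{perp} converge almost surely \cite{Ver79} and rules out $M=0$. The second says that $R$ is not constant.

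Two questions about $\nu$ have been studied since the 1970s: how fast its tail decays, and whether it has a density. When $|M|$ can exceed one, the first is the subject of Kesten's theorem \cite{Kes73}. For $Q=1$ and $0\le M<1$, Ko{\l}odziejek \cite{Kol17} proved that
\begin{equation}\label{tail}
\ln\P(R>x)\sim b\,x\ln\P(M>1-1/x),\qquad x\to\infty,
\end{equation}
with an explicit constant $b$, for three large classes of laws of $M$. (The sign $\sim$ means that the ratio tends to one.) In two of these classes the law of $M$ may be singular. A local form of \eqref{tail} therefore cannot even be stated until the second question is answered.

That question is easy when $\mu$ has a density. When $\mu$ is atomic, it contains the problem of Bernoulli convolutions, and the answer depends on the arithmetic of the atoms. Here we treat the generators between these extremes, and find that arithmetic stops playing a role almost at once. Under mild moment conditions, and for any dependence between $M$ and $Q$:
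\begin{itemize}
\item $\nu$ is absolutely continuous unless $\mu$ lives on an extremely thin set, in particular one of Hausdorff dimension zero. We determine how thin, and show that the threshold cannot be lowered.
\item $\nu$ has Hausdorff dimension one unless $\mu$ is purely atomic.
\end{itemize}
In the setting of \cite{Kol17} we obtain more: a H\"older condition on the law of $M$, together with negative moments, gives a smooth density which obeys \eqref{tail}. For example, if $M$ has a Cantor distribution of dimension $10^{-6}$ on $[0.001,0.002]$, then $1+M_1+M_1M_2+\ldots$ has a $C^\infty$ density.

The mechanism behind the first two results is the following. Moving $(M_j,Q_j)$ by $\delta$ moves $R$ by about $\delta|\Pi_{j-1}|$. Hence every scale $\delta$ at which $\mu$ is spread out produces a fluctuation of $R$ of a prescribed size $r$, through an index $j$ with $|\Pi_{j-1}|\approx r/\delta$. Distant scales use distant indices, so their fluctuations are nearly independent. If $K$ scales are available, then at resolution $r$ the law $\nu$ is a mixture of sums of $K$ coin tosses. Dimension one follows if $K\to\infty$, and a density exists if $K$ is much larger than $\ln\ln(1/r)$.

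Section \ref{sec:pre} shows how to count the available scales. Earlier work is reviewed in Section \ref{sec:prev}, and the theorems are stated in Section \ref{sec:main}. Section \ref{sec:dec} constructs the coin tosses, which are used for absolute continuity in Section \ref{sec:ac} and for dimension in Section \ref{sec:dim}. Section \ref{sec:smooth} deals with smoothness and with the tail of the density. Section \ref{sec:rem} says what is left open.

\section{Scales and entropy}\label{sec:pre}
We identify $g=(m,q)\in\RR^2$ with the map $g(x)=q+mx$. We write $|g|$ for the maximum norm and $B(\cdot,r)$ for a closed ball in the line or the plane. Integer parts are taken coordinatewise, and $H$ is Shannon entropy with natural logarithms. The letters $c,C$ denote positive constants that may change from line to line.

Let $\mu_0$ be a compactly supported probability measure on $\RR^2$. For an integer $l\ge0$ define
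\[
p_l=\sup\P\big(2^{-l-1}<|g-g'|\le2^{-l}\big),
\]
where the supremum is over all exchangeable pairs $(g,g')$ with marginals $\mu_0$. A \emph{window} is a finite interval $I$ of integers with $\sum_{l\in I}p_l\ge1$. A triple $(W,L,n)$ of positive integers is \emph{admissible} if $[L,n-L]$ contains $W$ windows whose mutual distances are at least $2L$.

\begin{lemma}\label{lem:win}
{\rm(i)} If $\mu_0$ has no atoms, then for any $W$ and $L$ the triple $(W,L,n)$ is admissible for all large $n$.

{\rm(ii)} There is $C=C(\mu_0)$ such that $(W,L,n)$ is admissible whenever every ball of radius $2^{-n}$ has $\mu_0$-measure at most $\exp(-CW(L+\ln n))$.
\end{lemma}

\begin{proof}
(i) Let $g$ have law $\mu_0$, and let $g'$ be a conditionally independent copy of $g$ given the dyadic square of side $2^{-k}$ containing $g$. Then $0<|g-g'|\le2^{-k}$ almost surely, so $\sum_{l\ge k}p_l\ge1$. Since $k$ is arbitrary, $\sum_lp_l=\infty$, and (i) follows.

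(ii) Let $g$ have law $\mu_0$ and let $u,u'$ be uniform on $[0,1)^2$, all three independent. Put $H_k=H(\lfloor2^kg+u\rfloor\mid u)$. Then
\[
H_{k+1}-H_k\le H\big(\lfloor2^{k+1}g+u'\rfloor\,\big|\,\lfloor2^kg+u\rfloor,u,u'\big).
\]
Let $g'$ be a conditionally independent copy of $g$ given $(\lfloor2^kg+u\rfloor,u)$, with $u'$ independent of $(g,g',u)$. Adding $g'$ to the conditioning does not change the right-hand side. That side is therefore at most $H(Z)$, where
\[
Z=\lfloor2^{k+1}g+u'\rfloor-\lfloor2^{k+1}g'+u'\rfloor\in\{-2,\ldots,2\}^2 .
\]
The pair $(g,g')$ is exchangeable and $|g-g'|\le2^{-k}$. Averaging over $u'$, we get
\[
z_k:=\P(Z\ne0)\le2^{k+2}\,\E|g-g'|\le4\sum_{l\ge k}2^{k-l}p_l .
\]
Moreover $H(Z)\le z_k\ln(24e/z_k)\le z_k\ln(24en)+1/n$, and also $H(Z)\le\ln25$. Summing over $k$ gives, for $0\le a<b\le n$,
\begin{equation}\label{incr}
H_b-H_a\le\min\Big\{(b-a)\ln25,\ \ 1+8\Big(1+\sum_{a\le l<b}p_l\Big)\ln(24en)\Big\}.
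\end{equation}

Now choose windows greedily. The first starts at $L$, each is as short as possible, and each of the others starts $2L$ after the end of its predecessor. If $(W,L,n)$ is not admissible, fewer than $W$ windows are completed by $n-L$. Then $[0,n)$ splits into at most $W$ intervals with $\sum p_l<2$ and at most $W+1$ intervals of length at most $2L$. By \eqref{incr} and $H_0<\infty$, we have $H_n\le C'W(L+\ln n)$ with $C'=C'(\mu_0)$. On the other hand, the hypothesis gives $H_n\ge CW(L+\ln n)$. So any $C>C'$ works.
\end{proof}

We shall use two known results. The first is Erd\H{o}s's form of the Littlewood--Offord lemma \cite{Erd45}. If $|d_i|\ge c$ and $\zeta_i$ are independent fair coins with values in $\{0,1\}$, then $\sum_{i\le K}\zeta_id_i$ falls in a given open interval of length $c$ with probability at most $K^{-1/2}$.

The second is a qualitative form of Bourgain's sum-product estimate (\cite[Theorem 7]{Bou10}; see \cite[Proposition 3.2]{BD17} for distinct factors). It is needed only in Section \ref{sec:smooth}.

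\begin{thm}[Bourgain]\label{bourgain}
For every $\kappa>0$ there is an integer $d$ with the following property. If $Y_1,\ldots,Y_d$ are independent, take values in a compact subset of $(0,\infty)$, and have $\kappa$-H\"older distribution functions, then $\E e^{i\xi Y_1\cdots Y_d}\to0$ as $|\xi|\to\infty$.
\end{thm}

\section{Previous results}\label{sec:prev}
For $0\le M\le1$, logarithmic tail asymptotics were obtained by Goldie and Gr\"ubel \cite{GG96}, Hitczenko and Weso{\l}owski \cite{HW09} and Ko{\l}odziejek \cite{Kol17}. Random $Q$ is treated further in \cite{Kol18,LBK25}. To state the result of \cite[Theorem 4.1]{Kol17}, let $Q=1$, let $M\in[0,1)$ have essential supremum one, and put $f(x)=-x\ln\P(M>1-1/x)$. Then \eqref{tail} holds with
\begin{equation}\label{const}
b=\begin{cases}
\big(\frac{a}{a-1}\big)^{a-1},& f\text{ regularly varying with index }a>1,\\
e,& f\text{ in de Haan's class }\Gamma,\\
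1,& f\text{ regularly varying with index $1$ and ultimately strictly convex.}
\end{cases}
\end{equation}
Precise asymptotics of the density are known when $M$ has the beta$(a,1)$ law and $Q$ is independent of $M$ and bounded above; see \cite{II26} and the references there. In that case $\nu$ has an explicit Laplace transform.

Grincevi\v{c}ius \cite{Gri74} proved that $\nu$ is either absolutely continuous or singular and continuous; see also \cite{AIR09}. The usual ways of deciding between the two require an absolutely continuous component of $M$ or $Q$, or decay of a characteristic function. We refer to \cite{BDM16} for this theory.

For finitely supported $\mu$, the law $\nu$ is a self-similar measure. It can be singular for arithmetic reasons \cite{Erd39}, and it is absolutely continuous for almost every parameter in suitable families \cite{Sol95,SSS18}. For individual measures there are the criteria of Varj\'u \cite{Var19}, Kittle \cite{Kit24}, and Kittle and Kogler \cite{KK24}. All of these need a quantitative separation between distinct compositions of the maps.

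The closest work on continuous singular generators that we know is by Hochman \cite{Hoc17}. Let $\Phi$ be a compact family of contracting similarities of the line whose attractor is not a point. Using the inverse theorem of \cite{Hoc14}, he proved that the attractor has dimension one if $\Phi$ has positive dimension. He conjectured the same for every uncountable $\Phi$, and showed that this would follow from the exact overlaps conjecture. We know of no earlier result that derives absolute continuity from the dimension of the generator.

Several ingredients below come from this literature. Proving absolute continuity by collecting independent fluctuations at each scale, and converting entropy into such fluctuations, is the strategy of \cite{Var19,Kit24,KK24}. In \cite{KK24} it is called variance summation, and a squared logarithm appears in the criterion there too. The difference here is that the fluctuations are drawn from the different scales of a single step, so no separation hypothesis is needed. Decompositions of a law into coin tosses are studied in \cite{AGKW09}. The second step in Section \ref{sec:dim} is in the spirit of local entropy averages \cite{HS12}. Conditioning on an unordered block of multipliers is a device used in \cite{SSS18}. Passing from a tail to a density by the Landau--Kolmogorov inequality is taken from \cite{FH19}.

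\section{Main results}\label{sec:main}
For $g\in\RR^2$ define
\[
\mathcal A(g)=\liminf_{r\to0}\frac{-\ln\mu(B(g,r))}{(\ln\ln(1/r))^2}.
\]

\begin{thm}\label{thm:ac}
{\rm(i)} Assume \eqref{A} and
\begin{equation}\label{B}
\E\big(|M|^\gamma+|M|^{-\gamma}+|Q|^\gamma\big)<\infty\quad\text{for some }\gamma>0 .
\end{equation}
If $\mu\{g\colon\mathcal A(g)=\infty\}>0$, then $\nu$ is absolutely continuous. In particular, this is so whenever $\mu$ is not concentrated on a Borel set of Hausdorff dimension zero.

{\rm(ii)} For every $A<\infty$ there is a generator satisfying \eqref{A}, with constant $M\in(0,1)$ and with $Q\in[0,1]$, such that $\mathcal A\ge A$ holds $\mu$-almost everywhere and $\nu$ is singular.
\end{thm}

The generators in (ii) have no atoms. The next theorem shows that their perpetuities are nevertheless as large as a singular law can be.

\begin{thm}\label{thm:dim}
Assume \eqref{A}. If $\mu$ is not purely atomic, then $\nu(E)=0$ for every Borel set $E$ of Hausdorff dimension less than one.
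\end{thm}

These theorems have a deterministic consequence. Its first part is Hochman's conjecture, obtained here without the exact overlaps conjecture. Its second part strengthens his theorem.

\begin{corollary}
Let $\Phi$ be a compact set of maps $x\mapsto q+mx$ with $0<|m|<1$, and suppose that its attractor $X$ is not a point. If $\Phi$ is uncountable, then $X$ has Hausdorff dimension one. If $\Phi$ has positive Hausdorff dimension, then $X$ has positive Lebesgue measure.
\end{corollary}

\begin{proof}
In the first case $\Phi$ carries a probability measure without atoms. In the second, by Frostman's lemma, it carries one that vanishes on sets of dimension zero. Mix this measure with point masses at two maps of $\Phi$ having different fixed points. The mixture $\mu$ satisfies \eqref{A} and \eqref{B}, and $\nu(X)=1$. Apply Theorem \ref{thm:dim} or Theorem \ref{thm:ac}(i).
\end{proof}

We now return to the sum $1+M_1+M_1M_2+\ldots$.

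\begin{thm}\label{thm:smooth}
Let $Q=1$ and $\P(0<M<1)=1$, and suppose that the distribution function of $M$ is H\"older continuous with some positive exponent.

{\rm(i)} If $\E M^{-s}<\infty$, then $\E e^{i\xi R}=O(|\xi|^{-t})$ for every $0<t<s$.

{\rm(ii)} If all negative moments of $M$ are finite, then $R$ has a $C^\infty$ density $\varrho$ with bounded derivatives. If in addition $M$ has essential supremum one, then for every $\epsilon>0$ and all large $x$,
\[
c\,\P(R>x)\le\varrho(x)\le C_\epsilon\,\P(R>x)^{1-\epsilon}.
\]
In particular, in each of the three cases of \eqref{const},
\[
\ln\varrho(x)\sim b\,x\ln\P(M>1-1/x).
\]
\end{thm}

\section{Decomposition at one scale}\label{sec:dec}
Assume \eqref{A}. Put $S_j=-\log_2|\Pi_j|$ and $\tau(x)=\min\{j\ge0\colon S_j\ge x\}$. The walk $S$ has positive finite drift, so its expected number of visits to a unit interval is bounded uniformly in the interval. Splitting according to the position before the passage, we get
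\begin{equation}\label{over}
\sup_{x\ge0}\P(S_{\tau(x)}>x+L)\le C\sum_{k\ge L}\P(S_1>k)
\end{equation}
for integers $L\ge1$. Define
\[
\Lambda(L)=\P(|R|>2^{L/2})+\sum_{k\ge L}\P(S_1>k).
\]
Then $\Lambda(L)\to0$ as $L\to\infty$. Under \eqref{B} we have $\E|M|^{\gamma'}<1$ for small $\gamma'>0$, hence $\E|R|^{\gamma'}<\infty$, and therefore
\begin{equation}\label{Lam}
\Lambda(L)\le Ce^{-cL}.
\end{equation}

\begin{proposition}\label{prop}
Assume \eqref{A}. Let $\mu_0$ be a probability measure with compact support in $\{m\ne0\}$ such that $\mu\ge\alpha\mu_0$ for some $\alpha>0$. There are positive constants $c_0,c_1,c_2,C,L_0$ with the following property.

Suppose that $(W,L,n)$ is admissible for $\mu_0$, that $L\ge L_0$, and that $W^2\le2^{L/4}$. Put $K=\lceil c_0W\rceil$. Then $\nu=\E\,\nu_\omega$ for a random probability measure $\nu_\omega$ which, outside an event of probability at most $e^{-c_0W}+CW\Lambda(L)$, is the law of
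\begin{equation}\label{coins}
y+2^{-n}\Big(\sum_{i=1}^K\zeta_id_i+\mathcal E(\zeta)\Big).
\end{equation}
Here $\zeta_1,\ldots,\zeta_K$ are independent fair coins with values in $\{0,1\}$. The numbers $y,d_i$ and the function $\mathcal E$ depend on $\omega$, and satisfy $c_1\le|d_i|\le c_2$ and $|\mathcal E|\le C2^{-L/4}$.
\end{proposition}

\begin{proof}
Choose $T$ such that $|m|\ge1/T$ on the support of $\mu_0$. By \eqref{over}, there is an integer $D\ge1$ with $\P(S_{\tau(x)}\ge x+D)\le1/4$ for all $x\ge0$. The support of $\nu$ contains two distinct points, and an affine function of norm one cannot be small at both. Hence there is $\eta\in(0,1)$ such that
\begin{equation}\label{eta}
\P\big(2\eta\le|v(R)|\le1/(2\eta)\big)\ge2\eta\qquad\text{whenever }v\in\RR^2,\ |v|=1 .
\end{equation}
Below, $L_0\ge D$ is taken large in terms of $T,D,\eta$ and $\nu$.

\emph{Step 1: the coupling.} Number the windows $I_1,\ldots,I_W$ from right to left, and write $n-I_w=[a_w,b_w]$. Put $a_{W+1}=b_W+2L$. Then $a_1\ge L$ and $a_{w+1}\ge b_w+2L$.

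In each window, some residue class modulo $D$ has $\sum p_l\ge1/D$. So we can choose numbers $\theta_l\in[0,\alpha p_l/2]$, vanishing outside these classes, such that
\[
\sum_{l\in I_w}\theta_l=\theta:=\frac{\alpha}{4D}\le\frac14\qquad\text{for each }w .
\]
For each $l$ with $\theta_l>0$ there is an exchangeable pair $(g,g')$ with marginals $\mu$ and the following properties. The event $g\ne g'$ has probability $\theta_l$, and on this event both points lie in the support of $\mu_0$ and $2^{-l-1}<|g-g'|\le2^{-l}$. To construct it, take a nearly optimal pair in the definition of $p_l$, restrict its law to this range of distances, and scale it to mass $\theta_l$. The result is symmetric and has marginals at most $\alpha\mu_0\le\mu$. Put the missing mass on the diagonal. We call this the \emph{$l$-pair}.

We generate pairs $(g_j,g_j')$ one after another. Let $\F_j$ be the $\sigma$-field of the first $j$ pairs, and compute $\Pi_j$, $S_j$ and $\tau$ from the maps $g_j=(M_j,Q_j)$. Step $j$ is a \emph{trial} for $l\in I_w$ if
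\[
\theta_l>0,\qquad j-1=\tau(n-l),\qquad S_{j-1}<n-l+D,
\]
and no earlier trial of window $w$ has produced two different maps. This is decided by $\F_{j-1}$. At most one $l$ qualifies, because the values of $l$ with $\theta_l>0$ are at least $D$ apart.

At a trial we draw $(g_j,g_j')$ as an $l$-pair. At any other step we draw $g_j=g_j'$ from $\mu$. If a trial of window $w$ gives $g_j\ne g_j'$, we call $j=j_w$ the \emph{switch} of that window. Each window has at most one switch.

Given $\F_{j-1}$, both $g_j$ and $g_j'$ have law $\mu$. Thus the $g_j$ are i.i.d. Moreover, for every stopping time $\sigma$, on $\{\sigma<\infty\}$ the variable
\[
R_\sigma=\lim_{k\to\infty}g_{\sigma+1}\circ\cdots\circ g_k(0)
\]
has conditional law $\nu$ given $\F_\sigma$.

For $\zeta\in\{0,1\}^W$, let $g_j^\zeta=g_j'$ if step $j$ is a trial of a window $w$ with $\zeta_w=1$, and $g_j^\zeta=g_j$ otherwise. The choice between $g_j$ and $g_j'$ is $\F_{j-1}$-measurable, so the $g_j^\zeta$ are also i.i.d.\ with law $\mu$. Hence their perpetuity $R^\zeta$ has law $\nu$ \emph{for every fixed $\zeta$}.

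\emph{Step 2: many good windows.} Put $\sigma_w=\tau(a_w-L)$ for $w\le W+1$. All trials of window $w$ take place at steps $j$ with $\sigma_w<j\le\sigma_{w+1}$.

Condition on $\F_{\sigma_w}$ and suppose that $S_{\sigma_w}\le a_w$. For each $l\in I_w$, the overshoot at $\tau(n-l)$ is less than $D$ with probability at least $3/4$. The window has a switch with probability at most $\theta\le1/4$. So, if $\theta_l>0$, a trial for $l$ takes place with probability at least $1/2$. Summing over $l$, the window has a switch with probability at least $\theta/2$.

At a switch define
\[
v_w=\frac{g_{j_w}'-g_{j_w}}{|g_{j_w}'-g_{j_w}|},\qquad
\widetilde R_w=g_{j_w+1}\circ\cdots\circ g_{\sigma_{w+1}}(0).
\]
We have $R_{j_w}-\widetilde R_w=R_{\sigma_{w+1}}\Pi_{\sigma_{w+1}}/\Pi_{j_w}$. Also $|\Pi_{\sigma_{w+1}}|\le2^{-b_w-L}$ and $|\Pi_{j_w}|\ge2^{-b_w-D}/T$. Therefore, for $L\ge L_0$,
\begin{equation}\label{trunc}
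|R_{\sigma_{w+1}}|\le2^{L/2}\quad\Longrightarrow\quad|R_{j_w}-\widetilde R_w|\le T2^{D-L/2}\le\eta/2 .
\end{equation}

Call window $w$ \emph{good} if it has a switch and $\eta\le|v_w(\widetilde R_w)|\le1/\eta$. This event belongs to $\F_{\sigma_{w+1}}$. By \eqref{eta} and \eqref{trunc}, a window with a switch is good with conditional probability at least $2\eta-\P(|R|>2^{L/2})\ge\eta$ given $\F_{j_w}$.

Let $J_w$ be the indicator that $w$ is good or $S_{\sigma_w}>a_w$. Then $J_w$ is $\F_{\sigma_{w+1}}$-measurable and $\P(J_w=1\mid\F_{\sigma_w})\ge\theta\eta/2$. Hence $\E e^{-\sum J_w}\le e^{-\theta\eta W/4}$. With $c_0=\theta\eta/8$ we obtain
\[
\P\Big(\sum_wJ_w<c_0W\Big)\le e^{-c_0W}.
\]

Let $\Omega_0$ be the event that $\sum J_w\ge c_0W$ and that, for every $w\le W$, we have $S_{\sigma_w}\le a_w$, $|R_{\sigma_{w+1}}|\le2^{L/2}$ and, if there is a switch, $|R_{j_w}|\le2^{L/2}$. By \eqref{over},
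\[
\P(\Omega_0^c)\le e^{-c_0W}+CW\Lambda(L).
\]
On $\Omega_0$ there are at least $K$ good windows.

\emph{Step 3: linearization.} For a window with a switch put
\[
\Delta_w=\Pi_{j_w-1}\big(g'_{j_w}(R_{j_w})-g_{j_w}(R_{j_w})\big).
\]
The definition of a trial gives $2^{-n-D-1}\le|\Pi_{j_w-1}|\,|g'_{j_w}-g_{j_w}|\le2^{-n}$. So on $\Omega_0$ every switch satisfies $|\Delta_w|\le2^{1+L/2}2^{-n}$. By \eqref{trunc}, every good window satisfies
\[
c_12^{-n}\le|\Delta_w|\le c_22^{-n},\qquad c_1=2^{-D-2}\eta,\quad c_2=2/\eta .
\]

Let $\Pi_j^\zeta$ be the products of the multipliers of the maps $g_j^\zeta$. Replacing $g_j$ by $g_j^\zeta$ successively for $j=1,2,\ldots$ gives the exact identity
\[
R^\zeta=R_0+\sum_w\zeta_w\Delta_w\,\frac{\Pi^\zeta_{j_w-1}}{\Pi_{j_w-1}},
\]
where the sum is over windows with a switch. A switch changes a multiplier by a factor within $T2^{-L}$ of one, because $l\ge L$. So each ratio above is within $2WT2^{-L}$ of one, and on $\Omega_0$,
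\[
\Big|R^\zeta-R_0-\sum_w\zeta_w\Delta_w\Big|\le4TW^22^{-L/2}2^{-n}\le4T2^{-L/4}2^{-n}.
\]

Finally, let $\zeta_1,\ldots,\zeta_W$ be fair coins, independent of each other and of $\F_\infty$. Then $R^\zeta$ still has law $\nu$. Let $\nu_\omega$ be its conditional law given $\F_\infty$ and all coins except those of the first $K$ good windows. These windows are determined by $\F_\infty$, so their coins remain independent and fair. On $\Omega_0$ the law $\nu_\omega$ has the form \eqref{coins}.
\end{proof}

\section{Absolute continuity}\label{sec:ac}
\subsection*{Proof of Theorem \ref{thm:ac}(i)}
By Egorov's theorem there is a compact set $E_0\subset\{m\ne0\}$ with $\mu(E_0)>0$ on which
\[
-\ln\mu(B(g,2^{1-n}))/(\ln n)^2\to\infty
\]
uniformly. Let $\mu_0=\mu(\,\cdot\mid E_0)$. A ball of radius $2^{-n}$ that meets $E_0$ lies in a ball of twice that radius centred in $E_0$. So Lemma \ref{lem:win}(ii) shows that, for any fixed $\beta>0$, the triple $(W,L,n)$ with $W=L=\lceil\beta\ln n\rceil$ is admissible for all large $n$. We apply Proposition \ref{prop} to this triple. Its constants do not depend on $\beta$.

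Choose a Schwartz function $\phi$ whose Fourier transform equals $1$ for $|\xi|\le1/c_2$ and vanishes for $|\xi|\ge2/c_2$. Put $\phi_n(x)=2^n\phi(2^nx)$ and $\psi_n=\phi_n-\phi_{n-1}$. We estimate $\|\psi_n*\nu_\omega\|_1$ when $\nu_\omega$ has the form \eqref{coins}.

The $L^1$ norm is unchanged if we translate and rescale so that $\psi_n$ becomes $\psi_0$. Dropping $\mathcal E$ changes it by at most $\|\psi_0'\|_1\sup|\mathcal E|\le C2^{-L/4}$. What remains, after centring, is a function $F$ with
\[
\widehat F(\xi)=\widehat\psi_0(\xi)\prod_{i=1}^K\cos(\xi d_i/2).
\]
On the support of $\widehat\psi_0$ we have $c_1/(4c_2)\le|\xi d_i/2|\le1$. So each cosine lies in $[0,\lambda]$, where $\lambda=\cos(c_1/(4c_2))<1$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\[
\|F\|_1\le C\big(\|\widehat F\|_2+\|\widehat F'\|_2\big)\le CK\lambda^K .
\]

For the exceptional $\omega$ we use $\|\psi_n*\nu_\omega\|_1\le\|\psi_0\|_1$. With \eqref{Lam}, this gives
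\[
\|\psi_n*\nu\|_1\le C\big(K\lambda^K+2^{-L/4}+e^{-c_0W}+W\Lambda(L)\big)\le Ce^{-cL},
\]
where $c$ does not depend on $\beta$. Take $\beta=2/c$. Then $\sum_n\|\psi_n*\nu\|_1<\infty$, so $\phi_n*\nu$ converges in $L^1$. It also converges weakly to $\nu$. Hence $\nu$ has a density.

For the last assertion, recall that the set of $g$ with $\liminf_{r\to0}\ln\mu(B(g,r))/\ln r=0$ has Hausdorff dimension zero, by the usual covering argument. Outside this set $\mathcal A=\infty$. \qed

\subsection*{Proof of Theorem \ref{thm:ac}(ii)}
Let $a=\max(2A,1)$, and choose an integer $N$ with $4\pi^2a/(N^2-1)\le1/8$. Let $Y_k$ be independent Bernoulli variables with means $\beta_k=\min(1/2,a/k)$. Put
\[
M=1/N,\qquad Q=\sum_{k\ge1}Y_kN^{-k}.
\]
Two digit sequences that differ in one of the first $n$ places give values of $Q$ more than $N^{-n}/2$ apart. Hence
\[
-\ln\mu\big(B((M,Q),N^{-n}/2)\big)\ge\sum_{k\le n}Y_k\ln(1/\beta_k)\sim\frac a2(\ln n)^2\quad\text{a.s.}
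\]
The last relation is Kolmogorov's strong law, which applies because $\sum_{k\ge2}\beta_k(\ln k)^{-2}<\infty$. Thus $\mathcal A\ge a/2\ge A$ almost everywhere.

Collecting equal powers of $N$, we have $R=\sum_{n\ge1}U_nN^{-n}\in[0,1]$. Here the $U_n$ are independent, and $U_n$ has the law of $Y_1+\ldots+Y_n$. Put
\[
Z_n=e^{2\pi iN^nR}=\prod_{d\ge1}\exp\big(2\pi iU_{n+d}N^{-d}\big).
\]
For $|t|\le1$ we have $|\E e^{itY_k}|^2\ge1-\beta_kt^2\ge e^{-2\beta_kt^2}$. Therefore
\[
|\E Z_n|\ge\exp\Big(-4\pi^2a\sum_{d\ge1}N^{-2d}\big(1+\ln(n+d)\big)\Big)\ge c\,n^{-1/8}.
\]

Choose complex numbers $u_j$ of modulus one with $u_j\E Z_{j^2}>0$, and let
\[
F_k(x)=\sum_{k<j\le2k}u_j\exp\big(2\pi iN^{j^2}x\big).
\]
Then $\E F_k(R)\ge ck^{3/4}$. Since $U_n\le n$, the variable $Z_{j^2}$ is within $O(j^2N^{-2j})$ of a function of $(U_n)_{j^2<n\le(j+1)^2}$, and these blocks are independent. So $F_k(R)$ has variance $O(k)$. On the other hand, $\int_0^1|F_k|^2=k$.

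By Chebyshev's inequality, the sets $\{x\in[0,1]\colon|F_k(x)|>k^{2/3}\}$ have $\nu$-measure tending to one and Lebesgue measure tending to zero. Hence $\nu$ is singular. \qed

\section{Dimension}\label{sec:dim}
This section proves Theorem \ref{thm:dim}. Let $\mu_0$ be the normalized restriction of the nonatomic part of $\mu$ to a compact subset of $\{m\ne0\}$ to which that part gives positive mass.

\subsection*{Step 1: convergence in probability}
We first show that, for every $\epsilon>0$,
\begin{equation}\label{inprob}
\P\big(\nu(B(R,r))\le r^{1-\epsilon}\big)\to1\qquad\text{as }r\to0 .
\end{equation}
Let $h_n=H(\lfloor2^nR\rfloor\mid\lfloor R\rfloor)$. Fix a large $W$. Then fix $L$ so large that, in Proposition \ref{prop}, $|\mathcal E|\le1$ and the exceptional probability is at most $2e^{-c_0W}$. By Lemma \ref{lem:win}(i), the proposition applies for all large $n$.

Put $k=\lfloor\frac12\log_2K\rfloor$, and let $V$ denote the variable \eqref{coins}. By the Littlewood--Offord lemma, each value of $\lfloor2^nV\rfloor$ has probability at most $CK^{-1/2}$. So $H(\lfloor2^nV\rfloor)\ge k\ln2-C$. The variance of $2^{n-k}V$ is bounded by a constant, so $H(\lfloor2^{n-k}V\rfloor)\le C$. These constants do not depend on $W$. Conditional entropy is nonnegative and concave in the underlying measure. Hence, for large $n$,
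\[
h_n-h_{n-k}=H\big(\lfloor2^nR\rfloor\,\big|\,\lfloor2^{n-k}R\rfloor\big)\ge(1-2e^{-c_0W})(k\ln2-C).
\]
Summing along steps of length $k$ and then letting $W\to\infty$, we get $h_n/n\to\ln2$.

Let $\mathcal D_n(x)$ be the dyadic interval of length $2^{-n}$ containing $x$, and put
\[
G_n=-\frac1n\log_2\frac{\nu(\mathcal D_n(R))}{\nu(\mathcal D_0(R))}.
\]
We have shown that $\E G_n\to1$. Counting intervals gives $\P(G_n>1+t)\le2^{-tn}$ for $t>0$, so $\E(G_n-1)^+\to0$. Consequently $G_n\to1$ in probability.

Finally, for $r\le2^{-n}$ the ball $B(R,r)$ is covered by $\mathcal D_n(R)$ and its two neighbours. Therefore $\E[\nu(B(R,r))/\nu(\mathcal D_n(R))]\le3$, and \eqref{inprob} follows.

\subsection*{Step 2: a mass distribution}
Let $\chi=\E S_1$ and $\epsilon\in(0,1/4)$. Choose $T$ with $\P(|R|\le T)\ge1-\epsilon$. For a large integer $N$ put $\delta=2^{-(1-\epsilon)\chi N}$. Cut the i.i.d.\ maps $g_j=(M_j,Q_j)$ into blocks of length $N$, and write the composition of the $i$th block as $x\mapsto U_i+V_ix$. With $R_j$ as in Section \ref{sec:dec}, we have $R_{(i-1)N}=U_i+V_iR_{iN}$. Define
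\[
\mathcal G=\big\{(u,v)\colon|v|\le\delta,\ \ \nu\big(B(u,4(T+1)\delta)\big)\le\delta^{1-2\epsilon}\big\}.
\]
For every $y\in\RR$,
\begin{equation}\label{block}
\P\big((U_1,V_1)\in\mathcal G,\ |U_1-y|\le(T+1)\delta\big)\le2\delta^{1-2\epsilon}.
\end{equation}
Indeed, suppose that this event is not empty, and let $u$ be a value taken by $U_1$ on it. If the event occurs together with the independent event $|R_N|\le T$, then $R\in B(u,4(T+1)\delta)$. This ball has $\nu$-measure at most $\delta^{1-2\epsilon}$, which gives \eqref{block}.

Call the index $i$ \emph{regular} if $(U_i,V_i)\in\mathcal G$ and $|R_{iN}|\le T$. If $|V_i|\le\delta$ and $|R_{iN}|\le T$, then $|U_i-R_{(i-1)N}|\le T\delta$. So the law of large numbers and \eqref{inprob} show that, for large $N$, an index is regular with probability at least $1-2\epsilon$. We also take $N$ so large that $2\delta^{1-2\epsilon}\le1$.

Put $r_k=2^{-(1+\epsilon)\chi Nk}$. Let $\Omega_k$ be the event that at least $(1-3\epsilon)k$ of the indices $1,\ldots,k$ are regular and that $|\Pi_{iN}|\ge r_k$ for all $i\le k$. By the ergodic theorem, almost surely $\Omega_k$ occurs for all large $k$.

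Fix $x\in\RR$, and let $y_i$ be the preimage of $x$ under the composition of the first $i-1$ blocks. On $\Omega_k\cap\{|R-x|\le r_k\}$ we have, for $i\le k$,
\[
|U_i+V_iR_{iN}-y_i|\le r_k/|\Pi_{(i-1)N}|\le|V_i| .
\]
So every regular $i\le k$ satisfies $(U_i,V_i)\in\mathcal G$ and $|U_i-y_i|\le(T+1)\delta$. The point $y_i$ is determined by the earlier blocks. We can therefore apply \eqref{block} block by block and sum over the possible sets of regular indices. This gives
\[
\P\big(\Omega_k\cap\{|R-x|\le r_k\}\big)\le2^k\big(2\delta^{1-2\epsilon}\big)^{(1-3\epsilon)k}\le r_k^{\,s},
\]
where
\[
s=\frac{(1-\epsilon)(1-2\epsilon)(1-3\epsilon)-2/(\chi N)}{1+\epsilon}.
\]

For each $k_0$, the measure $E\mapsto\P(\{R\in E\}\cap\bigcap_{k\ge k_0}\Omega_k)$ thus gives mass $O(r^s)$ to all balls of radius $r$. Hence it vanishes on sets of Hausdorff dimension less than $s$. These measures increase to $\nu$ as $k_0\to\infty$, and $s$ can be made arbitrarily close to one. \qed

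\section{Smoothness and the tail of the density}\label{sec:smooth}
\subsection*{Proof of Theorem \ref{thm:smooth}(i)}
Let $(M_j')$ be an independent copy of $(M_j)$. The differences $M_j-M_j'$ are bounded and have a H\"older distribution function. Let $d$ be the corresponding integer in Theorem \ref{bourgain}. Then, for every $k\ge d$,
\begin{equation}\label{raj}
\E\exp\Big(i\xi\prod_{j=1}^k(M_j-M_j')\Big)\to0\qquad\text{as }|\xi|\to\infty .
\end{equation}
For $k=d$, discard the event of small probability that some factor is close to zero, and split the rest according to the signs of the factors. For $k>d$, condition on the additional factors, which are almost surely nonzero.

Fix $N>d$. For a permutation $\sigma$ of $\{1,\ldots,N\}$ put
\[
A_\sigma=\sum_{k=0}^{N-1}M_{\sigma(1)}\cdots M_{\sigma(k)},\qquad\text{and let}\qquad
\varphi(\xi)=\frac1{N!}\sum_\sigma e^{i\xi A_\sigma}.
\]
Permuting $M_1,\ldots,M_N$ changes neither their joint law nor $\Pi_N$. So $\widehat\nu(\xi)=\E e^{i\xi R}$ satisfies
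\begin{equation}\label{perm}
\widehat\nu(\xi)=\E\big[\varphi(\xi)\,\widehat\nu(\xi\Pi_N)\big].
\end{equation}

Consider two permutations $\sigma,\sigma'$ for which the sets $\sigma(\{1,\ldots,k\})$ and $\sigma'(\{1,\ldots,k\})$ differ for some $k\ge d$. Take the largest such $k$, and let $I=\sigma(\{1,\ldots,k\})$. The polynomial $A_\sigma-A_{\sigma'}$ is affine in each variable. Its only monomial containing all $M_j$, $j\in I$, is $\prod_{j\in I}M_j$, with coefficient one. Applying the Cauchy--Schwarz inequality once in each of these variables, we get
\[
\big|\E e^{i\xi(A_\sigma-A_{\sigma'})}\big|^{2^k}\le\E\exp\Big(i\xi\prod_{j\in I}(M_j-M_j')\Big),
\]
which tends to zero by \eqref{raj}. For a given $\sigma$, the remaining $\sigma'$ agree with $\sigma$ at all places beyond $d$, so there are at most $d!$ of them. Hence
\[
\limsup_{|\xi|\to\infty}\E|\varphi(\xi)|^2\le d!/N!\,.
\]

Choose conjugate exponents $q\ge2$ and $q'$ with $tq'\le s$. Since $|\varphi|\le1$, H\"older's inequality gives
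\[
\limsup_{|\xi|\to\infty}\E\big[|\varphi(\xi)|\,\Pi_N^{-t}\big]\le(d!/N!)^{1/q}\big(\E M^{-tq'}\big)^{N/q'}.
\]
Fix $N$ so large that the right-hand side is less than $1/2$, and put $u(\xi)=|\xi|^t|\widehat\nu(\xi)|$. As $\Pi_N\le1$, equation \eqref{perm} yields
\[
u(\xi)\le\tfrac12\sup_{|\xi'|\le|\xi|}u(\xi')\qquad\text{for all large }|\xi| .
\]
The function $u$ is continuous, so it is bounded. \qed

\subsection*{Proof of Theorem \ref{thm:smooth}(ii)}
By part (i) and Fourier inversion, the density $\varrho$ exists and has bounded derivatives of all orders. Apply the Landau--Kolmogorov inequality on $[x,\infty)$ to the function $y\mapsto\P(R>y)$. For every $k\ge2$ it gives
\[
\varrho(x)\le C_k\,\P(R>x)^{1-1/k}\,\|\varrho^{(k-1)}\|_\infty^{1/k}.
\]
This is the upper bound.

For the lower bound we use the equation
\begin{equation}\label{dens}
\varrho(x)=\E\big[M^{-1}\varrho\big((x-1)/M\big)\big],
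\end{equation}
which holds for every $x$ because both sides are continuous. It shows that the open set $O=\{\varrho>0\}$ satisfies $1+mO\subset O$ for every $m>0$ in the support of $M$. In particular $O+1\subset O$.

Let $I\subset O$ be an open interval of length $\ell$. Since $M<1$ has essential supremum one, its support contains a point $m$ with $0<1-m<m\ell$. The intervals $1+m(I+k)$, $k=0,1,\ldots$, lie in $O$ and have length $m\ell$. Modulo one, each is the previous one shifted by $1-m$ to the left, so finitely many of them cover the circle. As $O+1\subset O$, the set $O$ contains a half-line $[a,\infty)$ with $a\ge1$.

Let $x>a+1$, and define $x_0=x$ and $x_j=(x_{j-1}-1)/M_j$. By \eqref{dens}, $\varrho(x_j)/\Pi_j$ is a nonnegative martingale. Let $\sigma$ be the first $j$ with $x_j\le a+1$. If $\sigma<\infty$, then $x_\sigma\ge x_{\sigma-1}-1>a$. Since $x_j=(x-\sum_{k<j}\Pi_k)/\Pi_j$, the event $R>x$ forces $\sigma<\infty$. Optional stopping, Fatou's lemma and $\Pi_\sigma\le1$ now give
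\[
\varrho(x)\ge\E\big[\varrho(x_\sigma);\,\sigma<\infty\big]\ge\Big(\min_{[a,a+1]}\varrho\Big)\,\P(R>x).
\]
The two bounds imply $\ln\varrho(x)\sim\ln\P(R>x)$, and the last assertion follows from \eqref{tail}. \qed

\section{Concluding remarks}\label{sec:rem}
\begin{enumerate}
\item The threshold in Theorem \ref{thm:ac} is optimal among all generators, but the example that shows this has constant $M$. We do not know whether $1+M_1+M_1M_2+\ldots$ can be singular when $M$ has no atoms and satisfies \eqref{A} and \eqref{B}. By Theorems \ref{thm:ac} and \ref{thm:dim}, such an $M$ would need $\mathcal A<\infty$ almost everywhere, and $\nu$ would still have dimension one.

\item The proof of Theorem \ref{thm:dim} uses only that $\sum_lp_l=\infty$. For finitely supported generators $p_l$ vanishes for large $l$, so nothing is claimed here about Bernoulli convolutions.

\item Theorem \ref{thm:smooth} needs a condition on the whole law of $M$, while Theorem \ref{thm:ac} needs one only on a part of it. Suppose that $Q=1$ and $\P(M=m)=\beta>m$ for some $m\in(0,1)$. Then $R$ is within $Cm^n$ of $1/(1-m)$ with probability at least $\beta^n/2$, so a density of $R$ cannot be bounded. Negative moments are needed as well. For uniform $M$, the function $|\widehat\nu(\xi)|$ is of exact order $1/|\xi|$, which matches the range of exponents in Theorem \ref{thm:smooth}(i).

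\item Theorem \ref{thm:smooth}(ii) transfers any logarithmic asymptotic formula from the tail to the density. It does not sharpen the asymptotics of $\P(R>x)$ itself.
\end{enumerate}

\end{document}
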